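# Invariant subvarieties of character varieties of free groups, and Wiegold's conjecture in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge5$ we classify the $\operatorname{Aut}(F_n)$-invariant subvarieties of the character varieties of $F_n$. We deduce Wiegold's conjecture for $n\ge5$ and all finite simple groups of Lie type whose characteristic is large in terms of the rank. For $n\ge3$ we prove Gelander's conjecture for compact simple groups, the Platonov–Potapchik conjecture, and the conjecture that inner automorphisms have virtually solvable image in every complex representation of $\operatorname{Aut}(F_n)$.

## 1. Introduction

Jambor [J], extending work of Plesken and Fabiańska, parametrises the quotients $\mathrm{PSL}_2(q)$ of an $n$-generator group by closed points of the ring of Fricke characters of $F=F_n$. Bridson, Evans, Liebeck and Segal [BELS] obtained quotient algorithms for the other Lie types. The group $\operatorname{Aut}(F)$ acts on these points by change of generators. The main structural question is whether this action accounts for all presentations of a simple group.

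**Wiegold's conjecture.** For $n\ge3$ and every finite simple group $S$, the group $\operatorname{Aut}(F_n)$ is transitive on $\operatorname{Epi}(F_n,S)$.

This is known for $\mathrm{PSL}_2(p)$ [Gi], for $\mathrm{PSL}_2(2^m)$ and the Suzuki groups [Ev], and for $\mathrm{PSL}_2(q)$ when $n\ge4$ [Ga]. For general Lie rank $r$, Avni and Garion [AGa] proved it when $n$ exceeds a constant $c(r)$. In large characteristic we replace $c(r)$ by $5$.

**Theorem A.** For every $r$ there is $p_0(r)$ with the following property. Let $S$ be a finite simple group of Lie type, twisted or not, of rank at most $r$ over any finite field of characteristic at least $p_0(r)$. Then $\operatorname{Aut}(F_n)$ is transitive on $\operatorname{Epi}(F_n,S)$ for all $n\ge5$.

Put $G=\mathrm{SL}_N(\mathbb C)$ and $X=X(F)=\operatorname{Hom}(F,G)/\!/G$. An *invariant variety* is an irreducible closed subvariety of $X$ that is stable under a finite-index subgroup of $\operatorname{Aut}(F)$. Given a reductive subgroup $L\le G$ and a surjection $\varepsilon:F\to L/L^0$, the characters of the lifts $F\to L$ of $\varepsilon$ form an invariant variety $Y(L,\varepsilon)$. We call these varieties *standard*. A *factor* means a proper free factor.

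**Theorem B.** If $n\ge5$, every invariant variety is standard. If $n\ge3$, every invariant variety in which unitary characters are Zariski dense is standard.

**Theorem C.** Let $n\ge3$ and let $\rho:F_n\to\mathrm{GL}_N(\mathbb C)$ be semisimple. The following are equivalent.

1. $\rho$ has finite image.
2. Every factor has virtually unipotent image.
3. The character of $\rho$ has finite $\operatorname{Aut}(F_n)$-orbit.

**Corollary D.** Let $\rho$ be a homomorphism from $F_n$ with dense image in a connected compact simple Lie group, where $n\ge3$. Then some factor of rank two has dense image, and the $\operatorname{Aut}(F_n)$-orbit of $\rho$ is dense. For $n\ge5$ the same holds for connected simple complex algebraic groups in the Zariski topology.

Gelander [Ge] conjectured, for $n\ge3$, that some factor has dense image. For general groups this was known only when $n$ is large in terms of the group [CDM, CV].

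**Corollary E.** All representations here are finite-dimensional and complex.

1. For $n\ge3$, every representation of $\operatorname{Aut}(F_n)$ maps $\operatorname{Inn}(F_n)$ to a virtually unipotent group.
2. For $n\ge3$, a representation of $F_n$ in which all primitive elements are unipotent has unipotent image.
3. For $n\ge5$, a representation of $F_n$ whose primitive elements have only finitely many characteristic polynomials has virtually solvable image.

Part 1 settles the conjecture arising from Formanek–Procesi [FP]; see [Lu]. Part 2 is the Platonov–Potapchik conjecture for $n\ge3$. Part 3 contains Zelmanov's conjecture for $n\ge5$. In arbitrary dimension, such conclusions were previously known in general only for the images of factors [FP, AGe].

We do not prove Theorem A for $n=3,4$ or in small characteristic, and $p_0(r)$ is not explicit.

**Method.** Sections 3–5 realise $F$ as the fundamental group of a punctured sphere and vary the complex structure. This gives two local-to-global principles, one for unitarity and one for rigidity. The second is a nonlinear relative of the theorem that lifts of pairs of pants generate the rational homology of a finite cover [BPS]. Sections 6–8 deduce Theorems C and B, and Section 9 gives the applications.

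## 2. Results used

Throughout, $n\ge3$. We use the following standard facts about complex algebraic groups. Levi subgroups exist and are conjugate under the unipotent radical. Reductive subgroups of $G$ are conjugate to subgroups defined over $\overline{\mathbb Q}$. For reductive $L\le G$, the map $L^n/\!/L\to X$ is finite [Vi], so standard varieties are closed. We also use four analytic theorems.

**(T)** For a semisimple representation of a closed surface group of genus at least two, the least energy of an equivariant map to the symmetric space is a plurisubharmonic (psh) function on Teichmüller space [To]; see also [Ts].

**(OT)** Let $\Delta$ be a disc with centre $0$, let $Z$ be a Stein manifold, and let $\Phi$ be psh on $\Delta\times Z$. A holomorphic top form on $\{0\}\times Z$ in $L^2(e^{-\Phi})$ extends to $\Delta\times Z$, with norm increased by a factor depending only on $\Delta$. This is the Ohsawa–Takegoshi theorem; see [De].

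**(LG)** A smooth loop $h_s$, $|s|=1$, of positive Hermitian matrices factors as $g_s^*g_s$, with $g_s$ holomorphic and invertible in the disc. If $g_0$ is required to be upper triangular with positive diagonal, the factorisation is unique and depends smoothly on parameters [PS, Theorem 8.1.1].

**(Sh)** Let $\theta$ be a reductive complex representation of the fundamental group of a smooth projective variety, and let $Z$ be a connected Zariski closed subset. If the fundamental group of the normalisation of each component of $Z$ has finite image under $\theta$, then so does $\pi_1(Z)$ [DY, Theorem A]. This goes back to [LR].

## 3. Equivariant maps on a pillowcase

In Sections 3–5, the constants $c,C>0$ depend only on $n$ and $N$ unless subscripts indicate otherwise. Let $\mathcal P$ be the space of Hermitian metrics of determinant one on $\mathbb C^N$, with Riemannian metric $\operatorname{tr}((h^{-1}dh)^2)$. It is a Hadamard manifold.

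### Heights

For $(g_1,\dots,g_k)\in G^k$ with $k\le n$, put
$$m(g_1,\dots,g_k)=\inf_{g\in G}\sum_j\|gg_jg^{-1}\|^2,$$
using the Hilbert–Schmidt norm. By Kempf–Ness theory, this is a continuous semialgebraic function of the character [Ne]. It is at least $kN$, with equality exactly for unitary characters.

Fix a basis $x_1,\dots,x_n$ of $F$ and an affine embedding of $X$. Put $\lambda(\rho)=\log m(\rho(x_1),\dots,\rho(x_n))$. Semialgebraic functions of one variable grow at most polynomially, so
$$c\log(2+|[\rho]|)\le\lambda(\rho)\le C\log(2+|[\rho]|).\tag{1}$$
Similarly, if $t\ge2$ and all $\|g_j\|\le t$, there is $g\in G$ with
$$\|g\|\le t^C,\qquad \sum_j\|gg_jg^{-1}\|^2<m(g_1,\dots,g_k)+1/t.\tag{2}$$
Indeed, the best bound for $\|g\|$ is finite by compactness and is semialgebraic in $t$.

### The surface

Let $(u,v)$ be coordinates on the sphere $(\mathbb R^2/2\mathbb Z^2)/\pm1$. Remove the four images of $\mathbb Z^2$ and $n-3$ further rational points, with common denominator $m_0$. Call the result $\Sigma$, identify $\pi_1\Sigma$ with $F$, and let $r$ denote flat distance to the punctures. An *equivariant map* on $\Sigma$ means a $\rho$-equivariant map from its universal cover to $\mathcal P$.

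For coprime integers $p,q$ and $\tau$ in the upper half-plane $\mathbb H$, put
$$\ell=pu+qv,\qquad P_\ell(\tau)=\frac{\operatorname{Im}\tau}{|q-p\tau|^2}.$$
The cylinder $0<\ell<1/m_0$ contains no puncture, and each of its sides contains at least two. So for a suitable basis $y_1,\dots,y_n$, the fundamental groups of the sides are
$$A_0=\langle y_1,\dots,y_k\rangle,\qquad A_1=\langle y_1\cdots y_k,y_{k+1},\dots,y_n\rangle,\qquad 2\le k\le n-1.$$
Both are factors. Let $\lambda_\ell$ be the height defined by this basis. It is comparable to $\lambda$, with constants depending on $\ell$.

For each $\rho$, fix $o\in\mathcal P$ moved at most $C\lambda(\rho)$ by every $\rho(x_i)$.

**Lemma 3.1.** Let $\kappa$ be the larger of the heights of $\rho|_{A_0}$ and $\rho|_{A_1}$. If both restrictions have unitary character, $\kappa$ may instead be any number in $(0,1]$. Put $\Lambda=\lambda_\ell(\rho)+\log^+(1/\kappa)$. There is a smooth equivariant map $h_\ell$ on $\Sigma$ with
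$$|dh_\ell(\xi)|\le C\Lambda|d\ell(\xi)|+C_\ell\,\kappa|\xi|/r$$
for all tangent vectors $\xi$. The first term can be omitted outside the cylinder. A fixed fundamental domain is mapped within distance $C_\ell\Lambda$ of $o$.

*Proof.* By (2), there is a point $o'$ within $C_\ell\lambda_\ell$ of $o$ that is moved at most $C\lambda_\ell$ by the $y_i$. By (2) again, there are points $o_0,o_1$ within $C\Lambda$ of $o'$ such that the generators of $A_j$ move $o_j$ at most $C\kappa$.

On side $j$, enlarged to contain the cylinder, take barycentres of $A_j$-translates of $o_j$ using a fixed partition of unity. Choose that partition independent of $r$ near the punctures. The resulting map has derivative at most $C_\ell\kappa/r$. In the middle third of the cylinder, interpolate geodesically between the two maps, with a parameter depending smoothly on $\ell$. Convexity of distance gives the estimate. ∎

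In particular, the first term is absent near the punctures.

### Energy

In oriented coordinates $(u,v)$, the energy density of a Hermitian-matrix-valued form $\psi$ for the complex coordinate $u+\tau v$ is
$$e_\tau(\psi)=\frac{\|\psi_v-\tau\psi_u\|^2}{\operatorname{Im}\tau}\,du\wedge dv.$$
We apply this to $dh$, written in an orthonormal frame. Note that $e_\tau(d\ell)=P_\ell(\tau)^{-1}du\wedge dv$.

For large $R$ put
$$\Sigma_R=\{r\ge e^{-R}\},\qquad M_R=\Sigma_R\times[0,1],\qquad S_R=\partial M_R.$$
Give the closed surface $S_R$ the following conformal structure:

- on the top, coordinates $(u,v)$ and parameter $\tau$;
- on the bottom, coordinates $(-u,v)$ and parameter $iR$;
- on each side annulus, coordinates (angle, height) and parameter $iR$.

Write $E_\tau(h)$ for the energy on $S_R$. The Beltrami coefficient is holomorphic in $\tau$, so these structures define a holomorphic map from $\mathbb H$ to Teichmüller space. The map $\pi_1S_R\to\pi_1M_R=F$ is onto.

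For a flat square $Q\subset\Sigma$, let $\operatorname{osc}(Q)^2$ be the mean of $d(h(z),h(z'))^2$ over $Q\times Q$, computed on a lift of $Q$. The Poincaré inequality gives
$$\operatorname{osc}(Q)^2\le C\int_Q|dh|^2.\tag{3}$$
Fix a finite family $\mathcal Q$ of overlapping squares covering loops that represent the $x_i$. Chaining along these loops shows that
$$\text{some point of }\mathcal P\text{ is moved at most }C\max_{Q\in\mathcal Q}\operatorname{osc}(Q)\text{ by every }\rho(x_i).\tag{4}$$

## 4. Unitarity is detected on factors

**Proposition 4.1.** Let $\mu$ be a probability measure on $X$ that is invariant under a finite-index subgroup of $\operatorname{Aut}(F)$ and satisfies $\int\lambda^2d\mu<\infty$. If almost every character is unitary on every factor, then almost every character is unitary.

*Proof.* Let $\rho$ be semisimple, with character unitary on every factor. Call a locally Lipschitz equivariant map on $\Sigma$ *tame* if $|dh|=O(1/(r\log(1/r)))$ at the punctures. Let $\mathcal E(\tau,\rho)$ be the infimum of $\int_\Sigma e_\tau(dh)$ over tame maps.

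*Capping.* Suppose $h$ is given on a circle about a puncture, with $\int|\partial_\theta h|^2\le\delta^2\le1$. We claim that $h$ has a tame extension over the punctured disc whose energy for $\tau=i$ is $O(\delta)$.

The monodromy $g$ has eigenvalues of modulus one. In a suitable orthonormal basis at a point of the image, it is triangular with off-diagonal entries $O(\delta)$. Rescaling this basis gives a ray $o_s$ of bounded speed with $d(o_s,go_s)=O(\delta e^{-s})$. First straighten $h$ across an annulus of modulus one. Then map the circle at further logarithmic depth $t$ to the geodesic from $o_s$ to $go_s$, where $s=\log(1+\delta t)$. In cylindrical coordinates the derivative is $O(\delta/(1+\delta t))$, which proves the claim.

*Subharmonicity.* We show that the least energy on $S_R$ tends to $\mathcal E(\tau,\rho)$ as $R\to\infty$.

For the upper bound, use a given tame map on the top, the map $h_v$ with $\kappa=R^{-2}$ on the bottom, and geodesic interpolation on the sides. On the sides the angular derivative is $O(1/R)$ and the vertical derivative is $O(\log R)$. So the bottom and sides contribute $O(\log^2R/R)$.

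For the lower bound, take a map of bounded energy on $S_R$. Around each puncture there is a circle of depth between $R/2$ and $R$ on which $\int|\partial_\theta h|^2=O(1/R)$. Cut there and cap.

Changing $\tau$ changes every energy by at most the quasiconformal distortion, so the convergence is locally uniform. By (T), $\mathcal E(\cdot,\rho)$ is continuous and subharmonic.

*Cusps.* Let $\tau$ tend to the cusp $q/p$ within a fixed cusp sector, and put $T=P_\ell(\tau)$. The distortion between $\tau$ and $i$ is $O(T)$. Take $h_\ell$ with $\kappa=T^{-2}$ and cap it at a fixed small radius. This gives
$$\mathcal E(\tau,\rho)=O\big((\lambda(\rho)+\log T)^2/T\big),$$
uniformly in $\rho$.

Therefore $\int\mathcal E(\tau,\rho)\,d\mu$ is finite, nonnegative and subharmonic, and tends to zero in every cusp sector. A finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$ acts affinely on $\Sigma$, preserving tameness and $\mu$. The integral descends to the corresponding finite-area quotient of $\mathbb H$, and vanishes by the maximum principle. By (3) and (4), almost every $\rho$ has $m(\rho(x_1),\dots,\rho(x_n))=nN$. ∎

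## 5. Rigidity is detected on factors

**Proposition 5.1.** Let $Z\subset X$ be an irreducible closed subvariety. Suppose that the restriction map $Z\to X(A)$ is constant for every factor $A$, and that the varieties $\varphi Z$, for $\varphi\in\operatorname{Aut}(F)$, have bounded degree. Then $Z$ is a point.

We need a substitute for energy that is psh jointly in $\tau$ and $\rho$.

**Lemma 5.2.** For large $R$ there are psh functions $\Phi_R$ on $\mathbb H\times\operatorname{Hom}(F,G)$ with the following properties.

(a) $\Phi_R(i,\rho)\ge c\lambda(\rho)^2-C_R$.

(b) Given $\ell$ and a compact set $\Delta\subset\mathbb H$, every sufficiently large $R$ satisfies
$$\Phi_R(\tau,\rho)\le C\lambda_\ell(\rho)^2/P_\ell(\tau)+O(1)\qquad(\tau\in\Delta,\ [\rho]\in Z).$$

The $O(1)$ may depend on $R,\ell,\Delta,Z$, but $c$ and $C$ do not.

We add a Wess–Zumino term to the energy, as in Donaldson's functional, and then use a version of Kiselman's minimum principle.

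*Proof.* Write $M=M_R$ and $S=S_R$.

**Step 1: the functional.** An equivariant map $h$ on $M$ is a metric on the flat bundle. In an orthonormal frame, let $a$ be the connection form, so that $da=-a\wedge a$. Then $\psi=a+a^*$ represents $-dh$. Put
$$\eta=\tfrac{2i}{3}\operatorname{tr}\psi^3,\qquad b(a)=-2i\operatorname{tr}(a\wedge a^*).$$
The real form $\eta$ is the pullback of a closed invariant form on $\mathcal P$. Expanding $\psi^3$ gives
$$db(a)=\eta+\tfrac43\operatorname{Im}\operatorname{tr}a^3.\tag{5}$$
On $S$, put $w=a_v-\tau a_u$, where $\tau$ denotes the parameter of the relevant piece. Another expansion gives
$$e_\tau(\psi)+b(a)=\Big(\frac{\|w+w^*\|^2}{\operatorname{Im}\tau}-4\operatorname{Im}\operatorname{tr}(wa_u)\Big)du\wedge dv.\tag{6}$$
Define
$$\mathcal D_\tau(h)=E_\tau(h)+\int_M\eta,\qquad \Phi_R(\tau,\rho)=\inf_h\big(\mathcal D_\tau(h)+R^{-1}E_i(h)\big),$$
where $h$ ranges over smooth equivariant maps on $M$.

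**Step 2: plurisubharmonicity.** Suppose $\tau$ and the flat connection $a$ depend holomorphically on a parameter $s$. The function $\|x\|^2/y$ is convex for $y>0$. So (5), (6) and Stokes' theorem show that $\mathcal D_\tau$ is subharmonic in $s$. So is $E_i$, which is convex in $a$.

The function $\Phi_R$ is locally an infimum of continuous functions, hence upper semicontinuous. Consider a holomorphic disc $(\tau_s,\rho_s)$, $|s|\le1$. Since $M$ retracts to a graph, the $\rho_s$ are the holonomies of a holomorphic family of flat connections on the trivial bundle.

Let $U$ be a continuous function on $|s|=1$ with $U>\Phi_R$. On each of finitely many arcs, one fixed metric makes the functional less than $U$. Interpolate on arbitrarily short arcs. This gives a smooth loop $h_s$ of metrics on which the mean of the functional is less than the mean of $U$.

Apply (LG) at every point of $M$ to write $h_s=g_s^*g_s$. Here $\det g_s=1$, since it has no zeros and has modulus one on the circle. The gauge transforms by $g_s$ form a holomorphic family of flat connections. The first paragraph of this step now bounds $\Phi_R(\tau_0,\rho_0)$ by the mean of $U$. Thus $\Phi_R$ satisfies the sub-mean inequality.

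**Step 3: primitives of $\eta$.** Let $f$ be a full flag in $\mathbb C^N$. In Gram–Schmidt frames adapted to $f$, the form $a$ is upper triangular with real diagonal, so $\operatorname{tr}a^3=0$. We obtain a primitive of $\eta$ on $\mathcal P$:
$$b_f=-2i\sum_{j<k}\psi_{jk}\wedge\overline{\psi_{jk}}.$$
Let $\nu$ span the line of $f$, and put $\beta_f(h)=\log h(\nu,\nu)$. Off-diagonal entries contribute nonnegatively to (6), so
$$e_\tau(\psi)+b_f\ge e_\tau(d\beta_f).\tag{7}$$

We claim that for any two flags, $b_f-b_{f'}=d\alpha$ with $|\alpha|\le C$. Let $I$ be the homotopy operator of geodesic contraction to the standard metric. Then $b_f=dIb_f+I\eta$, so it suffices to bound $Ib_f$.

Jacobi fields vanishing at the origin increase in length. Hence it suffices to bound, along a geodesic $e^{tH}$, the integral of the norm of the off-diagonal part of the velocity in the adapted frame. This integral is comparable to the length of the curve $e^{tH/2}f$ in the flag manifold. Diagonalise $H$. The unit Plücker vectors of the curve have coordinates of the form
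$$c_je^{m_jt}\Big(\sum_k|c_k|^2e^{2m_kt}\Big)^{-1/2}.$$
Each has constant argument and log-concave modulus, hence total variation at most $2$. The claim follows.

Now take a finite partition of unity $(\chi_j)$ on $M$ subordinate to simply connected open sets. Choose any flat flag $f_j$ on each set, and put $b_j=h^*b_{f_j}$. We claim that
$$\Big|\int_M\eta-\sum_j\int_S\chi_jb_j\Big|\le C_{R,\chi}\sqrt{E_i(h)},\tag{8}$$
uniformly in $\rho$, $h$ and the flags.

On overlaps we have $b_j-b_k=d\alpha_{jk}$ with $|\alpha_{jk}|\le C|dh|$, and
$$d\sum_j\chi_jb_j=\eta+\sum_{j,k}\chi_k\,d\chi_j\wedge d\alpha_{jk}.$$
Integration by parts bounds the left side of (8) by a constant times $\int_S|dh|+\int_M|dh|$.

Since $\mathcal P$ is contractible, the left side depends only on $h|_S$, so we may choose the extension to $M$. Put $\delta=\int_S|dh|$. The $L^1$ Poincaré inequality on a connected compact part of the cover of $S$ gives a point at mean distance $O(\delta)$ from $h$, moved $O(\delta)$ by the generators. Barycentres of its translates give an $O(\delta)$-Lipschitz equivariant map on $M$. Interpolating geodesically with $h|_S$ in a collar produces an extension with $\int_M|dh|=O(\delta)$. Cauchy–Schwarz now gives (8).

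**Step 4: the upper bound.** Use $h_\ell$ on the top, $h_v$ on the bottom, and the geodesic homotopy between them on $M$. The numbers $\kappa$ are constant on $Z$. Lemma 3.1 gives
$$E_\tau(h)\le\big(C/P_\ell(\tau)+C_\ell/R\big)\lambda_\ell^2+O(1),\qquad E_i(h)\le C_\ell\lambda_\ell^2+O(1).$$
Since $|b_j|\le Ce_\tau(\psi)$, inequality (8) bounds $|\int_M\eta|$ by $CE_\tau(h)+O(\lambda_\ell)$. This proves (b).

**Step 5: the lower bound.** Fix $h$, and write $E=E_i(h)$ and $\mathcal D=\mathcal D_i(h)$. Divide a square $Q$ on the top into $K^2$ equal squares, and let $Q'$ be one with least oscillation. Choose $o'\in\mathcal P$ such that the mean of $d(o',h)^2$ on $Q'$ is at most $\operatorname{osc}(Q')^2$.

Let $\gamma(h)$ be the logarithm of the largest eigenvalue of $h$ relative to $o'$. It is comparable to $d(o',h)$. For a uniformly random $o'$-unit vector $\nu$, put $\beta(h)=\log h(\nu,\nu)$. If $e$ is a top unit eigenvector, then
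$$0\le\gamma(h)-\beta(h)\le-\log|\langle\nu,e\rangle|^2.$$
The right side has bounded second moment. So we can fix $\nu$ such that $(\gamma-\beta)^2$ has mean at most $C$ on $Q$. Call the resulting function $\beta_Q$.

Its mean on $Q'$ has modulus at most $C\operatorname{osc}(Q')$. The scalar Poincaré inequality therefore gives
$$\operatorname{osc}(Q)^2\le C\operatorname{osc}(Q')^2+C_K\int_Q|d\beta_Q|^2+C.$$
The first constant is independent of $K$. Fix $K$ with $C/K^2\le1/2$.

Subdivide a square of $\mathcal Q$ repeatedly, and let $W_j$ be the sum of $\operatorname{osc}(Q)^2$ over the squares of level $j$. Choose a partition of unity having, for each such $Q$, a member that is at least $1/10$ on $Q$. Give that member a flag defining $\beta_Q$. Then (7) and (8) yield
$$W_j\le\tfrac12W_{j+1}+C\mathcal D+C_{R,j}(\sqrt E+1).$$
By (3), $W_k\le CE$. Iterating $k$ times gives
$$\mathcal D\ge cW_0-C2^{-k}E-C_{R,k}(\sqrt E+1).$$
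Take $k$ with $C2^{-k}<1/(2R)$. Then $\mathcal D+E/R\ge cW_0-C_R$. By (4), some square in $\mathcal Q$ has $W_0\ge c\lambda^2-C$. This proves (a). ∎

*Proof of Proposition 5.1.* Suppose $d=\dim Z>0$. We compare spaces of holomorphic functions for different $\tau$, in the spirit of Berndtsson's work on Bergman kernels.

Choose a smooth affine locally closed variety $Z'\subset\operatorname{Hom}(F,G)$ that is dominant and generically finite over $Z$. After shrinking it, $d$ coordinate functions of $X$ give an étale map $\pi:Z'\to\mathbb C^d$. Let $dV$ be the pullback of Lebesgue measure.

For each $\ell$, compose the change of basis defining $\lambda_\ell$ with a general linear projection. By (1) and the degree hypothesis, this gives $\pi_\ell:Z'\to\mathbb C^d$ of degree at most a fixed number $D$, with
$$\lambda_\ell\le C\log^+|\pi_\ell|+O(1).$$

**Choice of parameters.** Let $\Theta$ be arbitrarily large. There are a finite set $\mathcal L$ of forms $\ell$ and a circle centred at $i$, in the disc model, on which $P=\max_{\ell\in\mathcal L}P_\ell$ has mean greater than $\Theta$.

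Otherwise each such maximum would have a harmonic majorant with value at most $\Theta$ at $i$. The $P_\ell$ are Poisson kernels, so the Herglotz measure of that majorant has an atom of mass at least $P_\ell(i)=1/(p^2+q^2)$ at each corresponding cusp. The sum of these numbers over coprime pairs diverges, which is a contradiction.

Thicken the circle to an annulus whose normalised area measure $\omega$ satisfies $\int P\,d\omega>\Theta$. Choose a relatively compact disc $\Delta$ centred at $i$ containing the annulus. Choose $R$ so that Lemma 5.2(b) holds on $\overline\Delta$ for all $\ell\in\mathcal L$. For holomorphic functions on $Z'$, put
$$\|f\|_\tau^2=\int_{Z'}|f|^2e^{-\Phi_R(\tau,\cdot)}dV.$$
Below, $m\to\infty$ and $J=m^d$. The constants $C_1,c_1,c_2$ are independent of $\Theta$, $\mathcal L$ and $R$.

**A large determinant.** By Lemma 5.2(a), the $J$ monomials $\pi^\alpha$ with $0\le\alpha_j<m$ satisfy $\log\|\pi^\alpha\|_i\le C_1m^2+O(1)$. By (OT) and Jensen's inequality, they extend to holomorphic functions $f_\alpha(\tau,\cdot)$, $\tau\in\Delta$, with
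$$\int\log\|f_\alpha(\tau,\cdot)\|_\tau\,d\omega\le C_1m^2+O(1).\tag{9}$$

Choose nonzero polynomials $g_\ell$ such that $\pi_\ell$ is finite étale over $\{g_\ell\ne0\}$. Fix a small closed polydisc $\Omega\subset Z'$, in the coordinates $\pi$, on which no $g_\ell\circ\pi_\ell$ with $\ell\in\mathcal L$ vanishes. Let $y_1,\dots,y_J\in\Omega$ be a translated and scaled grid of $m$-th roots of unity. Put $V(\tau)=\det(f_\alpha(\tau,y_j))$. The Vandermonde formula gives
$$\log|V(i)|\ge-O(mJ).\tag{10}$$

**An upper bound for determinants.** Fix $\tau\in\Delta$ and $\ell\in\mathcal L$ with $P_\ell(\tau)=P(\tau)$. The distance from $z$ to $\{g_\ell=0\}$, and the modulus of the Jacobian of $\pi$ with respect to $\pi_\ell$, are bounded below by constant multiples of $|g_\ell(z)|^k(1+|z|)^{-k'}$ for suitable $k,k'$. Hence, for some $k$, the mean value inequality gives
$$\log\max_{\pi_\ell(y)=z}|g_\ell(z)^kf(y)|\le\frac{C(\log^+|z|)^2}{P(\tau)}+O(1+\log^+|z|)$$
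whenever $\|f\|_\tau\le1$. The left side is locally bounded above, so it extends to a psh function on $\mathbb C^d$.

Fix $z_0\in\pi_\ell(\Omega)$. Require $f$ to vanish to order $\nu=\lfloor m/(2D)^{1/d}\rfloor$ at every point above $z_0$. This imposes at most $J/2$ linear conditions. The Schwarz lemma on the ball of radius $e^t$ about $z_0$ gives
$$\log\sup_\Omega|f|\le-\nu t+Ct^2/P(\tau)+O(t+\nu).$$
With $t=\nu P(\tau)/(2C)$, this is at most $-c_1P(\tau)m^2+O(m)$, uniformly in $\tau\in\Delta$.

Thus every $J$-dimensional space of functions of finite norm has an orthonormal basis in which at least half the members satisfy this bound. The other members are $O(1)$ on $\Omega$. Expanding the determinant in that basis, and using Hadamard's inequality for the change of basis, gives
$$\log|V(\tau)|\le\sum_\alpha\log\|f_\alpha(\tau,\cdot)\|_\tau-c_2P(\tau)m^2J+O(mJ).$$
Since $\log|V|$ is subharmonic, (9) and (10) imply
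$$-O(mJ)\le(C_1-c_2\Theta)m^2J+O(mJ).$$
This is false for large $m$ once $\Theta>C_1/c_2$. ∎

## 6. Finite images

We prove (2)⇒(1) in Theorem C. Adding the inverse determinant as a summand, we may assume that $\rho$ takes values in $G$.

The eigenvalues of elements of factors are roots of unity of bounded degree over a finitely generated field. So their traces lie in a finite set. Proposition 5.1 therefore applies to each component of the Zariski closure of the orbit of $[\rho]$, and the orbit is finite.

Proposition 4.1, applied to the uniform measure on this orbit, shows that $\rho$ is unitary. Hence every factor has finite image.

Replace $\rho$ by an irreducible summand. Let $\Gamma\le\operatorname{Aut}(F)$ be the stabiliser of its character, which has finite index. Schur's lemma gives a projective representation $\theta$ of $\Gamma$ that extends $\rho$ on $\operatorname{Inn}(F)$. It is irreducible, so its Zariski closure is reductive. It kills every automorphism that fixes $\rho$ as a homomorphism. We regard $\theta$ as linear through the adjoint representation.

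Let $B$ be $\mathbb P^1$ minus $n$ points, and let $U$ be $B\times B$ minus the diagonal. The fibre of $U\to B$ has fundamental group $F$, so conjugation gives a homomorphism $\pi_1U\to\operatorname{Aut}(F)$. Compactify $U$ to $\overline U$ by blowing up $\mathbb P^1\times\mathbb P^1$ at the points $(b,b)$ with $b\notin B$.

Each singular fibre has two components, with $3$ and $n$ special points respectively. For either component, the fundamental group of a tubular neighbourhood intersected with $U$ is $A\times\langle\gamma\rangle$. Here $A$ is a factor, and the meridian $\gamma$ acts as a Dehn twist: it fixes $A$ and conjugates the other side by an element of $A$. Since $\rho(A)$ is finite, a finite-index subgroup of $A\times\langle\gamma\rangle$ fixes $\rho$. The meridians of the horizontal boundary curves are primitive elements of $F$, and also have finite-order images.

By Selberg's lemma, there is a finite étale cover $U'\to U$ on whose fundamental group $\theta$ is defined and has torsion-free image. Choose a smooth projective compactification $W$ of $U'$ mapping to $\overline U$. Every boundary meridian lies in one of the local groups above, so it has trivial image. Hence $\theta$ factors through $\pi_1W$.

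A loop on an irreducible component of a fibre $W_b$, $b\notin B$, can be pushed into $U'$ within the preimage of one of the tubular neighbourhoods. Its image is therefore trivial too. By (Sh), each connected component of $W_b$ has finite image.

Nearby fibres lie in a neighbourhood that retracts onto $W_b$. Consequently a finite-index subgroup of $F$ has finite image under $\theta$. The determinant of $\rho$ has finite image, because the generators have finite order. So $\rho(F)$ is finite. ∎

## 7. Generic points and the unitary case

Let $Y$ be an invariant variety, stable under a finite-index subgroup $\Gamma$ and defined over a countable algebraically closed field $k\subset\mathbb C$. Call $\rho$ *generic* if it is semisimple and its character lies in $Y$ but in no proper $k$-subvariety of $Y$. Any two generic representations differ by conjugation and an element of $\operatorname{Aut}(\mathbb C/k)$.

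For $A\le F$, let $H_A$ be the Zariski closure of $\rho(A)$. Write $U_A$ for its unipotent radical and $\mathfrak h_A$ for its Lie algebra. The group $L=H_F$ is reductive. We often write $x$ for $\rho(x)$. For a module $V$, the span of the subspaces $(1-a)V$, $a\in A$, is denoted $[A,V]$. "Very general" means outside a countable union of proper subvarieties.

**Lemma 7.1.** Let $\rho$ be generic and $F=A*\langle y_1,\dots,y_j\rangle$. For $u\in(H_A^0)^j$, let $\rho_u$ agree with $\rho$ on $A$ and send $y_i$ to $u_i\rho(y_i)$. Then $[\rho_u]\in Y$, and $\rho_u$ is generic for very general $u$.

*Proof.* The group $\Gamma$ contains the moves $y_i\mapsto w_iy_i$ for all $w_i$ in some finite-index subgroup of $A$. Taking Zariski closures proves the first claim. The family contains $\rho$, so its very general member has generic character. The Zariski closure of the image of that member lies in $L$ and has reductive quotient of dimension $\dim L$. It therefore contains $L^0$, and the member is semisimple. ∎

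Write $A_i$ for the factor generated by the $x_j$ with $j\ne i$.

**Lemma 7.2.** If $H_{A_i}^0=L^0$ for all $i$, then $Y$ is standard. Conversely, if $Y$ is standard, then $H_B^0=L^0$ for every factor $B$ of rank at least two.

*Proof.* For the first statement, Lemma 7.1 lets us replace the generators, one at a time, by very general elements of their $L^0$-cosets. So $Y$ contains the corresponding variety $Y(L,\varepsilon)$. That variety is defined over $k$ and contains $[\rho]$, so the two are equal.

For the converse, write $Y=Y(L_1,\varepsilon)$ and let $K$ be a maximal compact subgroup of $L_1$. Closed subgroups $K'\le K$ form countably many conjugacy classes. The pairs lying in a conjugate of $K'$ form a set of dimension at most $\dim K+\dim K'$. So almost every pair generates a subgroup whose closure contains $K^0$. Finally, almost every $K$-valued lift of $\varepsilon$ is generic. ∎

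*End of the proof of Theorem C.* The implication (1)⇒(3) is clear. For (3)⇒(2) we use a norm comparison in the spirit of Formanek–Procesi and Gersten.

Take $Y=\{[\rho]\}$. The conjugacy class of $\rho$ is closed, so it contains every $\rho_u$. Let $F=A*\langle y\rangle$. Differentiating, each $\xi\in\mathfrak h_A$ equals $(1-y)\zeta$ for some $A$-fixed $\zeta\in\mathfrak{sl}_N$. Since $y$ preserves the trace form,
$$\operatorname{tr}\xi^2=2\operatorname{tr}(\xi\zeta).$$
So the trace form vanishes on $[A,\mathfrak h_A]$. It is nondegenerate on the semisimple $A$-module $\operatorname{Lie}(H_A/U_A)$. Hence $A$ acts trivially on that module.

For a basis element $x$ and $\xi\in\mathfrak h_{\langle x\rangle}$, multiply two other basis elements by $e^{s\xi}$ and $e^{-s\xi}$. The same computation gives $\operatorname{tr}\xi^2=\pm2\operatorname{tr}(\xi\zeta)$ with both signs and the same $\zeta$. So $H_{\langle x\rangle}$ contains no nontrivial torus.

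The image of $A$ in $H_A/U_A$ is thus centre-by-finite and generated by elements of finite order. It is finite. ∎

**Proposition 7.3.** If unitary characters are Zariski dense in $Y$, then $Y$ is standard.

*Proof.* The unitary representations with character in $Y$ form a finite union of connected real-analytic manifolds. One of them has Zariski dense image in $Y$, so it contains a generic $\rho$. All the groups $H_A$ are then reductive.

Fix $i\ne j$, and put $A=A_i$, $A'=A_j$, $B=A\cap A'$ and $y=x_i$. Choose a $G$-module $V$, with an $\mathrm{SU}(N)$-invariant inner product, and a vector $v\in V$ whose stabiliser is $H_{A'}$.

The dimension of the fixed space of $\rho_u(A')$, for $u\in H_A^0$, takes its generic value at $u=1$. So these spaces form a vector bundle near $1$. Extending $v$ to a local section and differentiating gives
$$\mathfrak h_Av\subset(1-y)V^B.\tag{11}$$

Let $w\in[B,\mathfrak h_A]v$, and write $w=(1-y)z$ with $z\in V^B$. Then $w\perp z$, so
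$$\|z\|^2=\|yz\|^2=\|z\|^2+\|w\|^2.$$
Hence $w=0$. Thus $[B,\mathfrak h_A]\subset\mathfrak h_{A'}$.

By symmetry and the semisimplicity of $x_m$, the space
$$\mathfrak n_m=(1-x_m)\mathfrak h_{A_j}$$
is independent of $j\ne m$. Put $\mathfrak s_m=\mathfrak n_m+\mathfrak h_{\langle x_m\rangle}$. This lies in $\mathfrak h_{A_j}$ for every $j\ne m$. Moreover
$$\mathfrak h_{A_i}=\sum_{m\ne i}\mathfrak s_m.$$
Indeed, the $\mathfrak n_m$ span $[A,\mathfrak h_A]$, and the group $H_A/[H_A,H_A^0]$ has finite commutator subgroup.

For $m\ne i$, choose $l\notin\{i,m\}$. Then $(1-x_i)\mathfrak s_m\subset(1-x_i)\mathfrak h_{A_l}=\mathfrak n_i$. Therefore $(1-y)\mathfrak h_A\subset\mathfrak h_{A'}$, which says that $y$ fixes $\mathfrak h_Av$ pointwise. By (11), this space also lies in $(1-y)V$, so it is zero.

It follows that all the $H_{A_i}^0$ are equal to one group $I$, which is normal in $L$. Each elementary Nielsen move leaves some corank-one coordinate factor unchanged, so $I$ is the same for every basis. Thus every factor has finite image in $L/I$. By Theorem C, $L/I$ is finite. Lemma 7.2 finishes the proof. ∎

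## 8. Finding unitary points when $n\ge5$

Let $n\ge5$ and let $\rho$ be generic. The groups $H_A$ need not now be reductive. We show that their Levi subgroups agree, glue them, and apply Sections 4 and 5.

**Lemma 8.1.** Let $D\le G$ and $y_1,\dots,y_j\in G$. Let $\xi_1,\dots,\xi_j$ be traceless Hermitian matrices with integer eigenvalues. Assume that $\sum_i\langle\xi_iw,w\rangle=0$ for every $D$-eigenvector $w$ in every $G$-module with an $\mathrm{SU}(N)$-invariant inner product.

If a virtual character of $G$ vanishes on $\langle D,t^{\xi_1}y_1,\dots,t^{\xi_j}y_j\rangle$ for all $t\in\mathbb C^*$, then it vanishes on the group $D^+$ generated by $D$ and all the $t^{\xi_i}$.

*Proof.* Regard $H=\langle D,t^{\xi_1}y_1,\dots,t^{\xi_j}y_j\rangle$ as a subgroup of $\mathrm{SL}_N(\mathbb C(t))$. Let $V$ be a $G$-module and $W\subset V\otimes\mathbb C(t)$ an $H$-invariant subspace. We claim that its limit $W(0)$ in the Grassmannian is $D^+$-invariant.

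Passing to an exterior power, assume that $W$ is a line. The eigenvalue of $t^{\xi_i}y_i$ on it has no zero or pole in $\mathbb C^*$, so it equals $c_it^{m_i}$. A generator $w(t)$ satisfies
$$y_iw(t)=c_it^{m_i-\xi_i}w(t).$$
Let $w_0$ and $w_\infty$ be unit vectors spanning the limit lines at $0$ and $\infty$. Both are $D$-eigenvectors. The equation shows that every $\xi_i$-weight occurring in $w_0$ is at most $m_i$, and every weight occurring in $w_\infty$ is at least $m_i$. Hence
$$0=\sum_i\langle\xi_iw_0,w_0\rangle\le\sum_im_i\le\sum_i\langle\xi_iw_\infty,w_\infty\rangle=0.$$
Equality forces $\xi_iw_0=m_iw_0$, which proves the claim.

So each $H$-subquotient $M=W_2/W_1$ has a reduction $M(0)=W_2(0)/W_1(0)$ that is a $D^+$-module. Let $\theta:M\to M'$ be an isomorphism of such subquotients. Choose bases of their lattices over $\mathbb C[t]_{(t)}$ with $\theta e_l=t^{a_l}e_l'$. The graph of $t^{-a}\theta$ has limit spanned by
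$$e_l\ \ (a_l>a),\qquad e_l+e_l'\ \ (a_l=a),\qquad e_l'\ \ (a_l<a).$$
This limit is $D^+$-invariant for every $a$. So $M(0)$ and $M'(0)$ have invariant filtrations with isomorphic graded pieces, and their characters agree.

If the characters of two $G$-modules agree on $H$, the modules have the same $H$-composition factors. Their characters therefore agree on $D^+$. ∎

Write $\operatorname{rk}H$ for the dimension of a maximal torus of an algebraic group $H\le G$. This is also the dimension of the set of characteristic polynomials of $H$. The regular class functions on $G$ that vanish on $H$ are spanned by virtual characters. Also, a trace identity over $\mathbb Q$ that holds for $\rho$ holds throughout $Y$. Lemmas 7.1 and 8.1 therefore give the following statement.

> $(*)$ Suppose $F=A*\langle y_1,\dots,y_j\rangle$ and $B\le A$. Suppose $D\le H_B$ and $t^{\xi_i}\in H_A^0$ satisfy the inner-product hypothesis of Lemma 8.1. Then the characteristic polynomials of $D^+$ lie in the closure of those of $H_{\langle B,y_1,\dots,y_j\rangle}$.

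For a free group of rank $m$ with a given basis, consider the poset of coordinate factors of rank at least two. Taking complements identifies it with the face poset of the $(m-3)$-skeleton of a simplex. It is connected for $m\ge4$ and simply connected for $m\ge5$. Using Nielsen moves, the poset of all factors of rank at least two is connected for $m\ge4$.

**Lemma 8.2.** If $B\le A$ are factors of rank at least two, then $H_B^0\to H_A^0/U_A$ is onto.

*Proof.* **Equality of toral ranks.** Let $F=A*\langle y_1,y_2\rangle$. Conjugate a maximal torus of $H_A$ to be diagonal. Apply $(*)$ with $B=D=1$ and $(\xi_1,\xi_2)=(\xi,-\xi)$, where $\xi$ runs over the cocharacters of that torus. This gives
$$\operatorname{rk}H_A\le\operatorname{rk}H_{\langle y_1,y_2\rangle}.$$
So disjoint pairs in a basis give groups of equal toral rank. The disjointness graph of pairs is connected for $n\ge5$, and each elementary Nielsen move preserves some pair. Hence $\operatorname{rk}H_B$ takes a single value $r$ on all factors of ranks $2,\dots,n-2$.

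Now let $F=A*\langle y\rangle$, and let $B\le A$ be a factor of rank two. Put a maximal torus $T$ of $H_B$ inside a maximal torus of a Levi subgroup $L_A$ of $H_A$. After conjugation, both the larger torus and $L_A$ are stable under Hermitian adjoints.

Let $\alpha$ be a root of $L_A^0$ that is nontrivial on $T$. Apply $(*)$ with $D=T$ and $\xi=e_\alpha+e_{-\alpha}$, where $e_{-\alpha}=e_\alpha^*$ belong to an $\mathfrak{sl}_2$-triple. The closure of $D^+$ contains $T$ and the coroot $\alpha^\vee$. Since $\langle B,y\rangle$ has rank $3\le n-2$, that coroot must lie in $T$.

By connectedness of irreducible root systems, $T$ contains a maximal torus of every simple factor on which it acts nontrivially. Its normal closure $J_B$ in $H_A^0/U_A$ therefore has toral rank $r$.

Define $J_B$ in the same way for every factor $B$ of $A$ of rank at least two. Nested factors have a common maximal torus, so $J_B=J$ is independent of $B$. In particular, $J$ is normal in $H_A/U_A$. Every factor of $A$ has virtually unipotent image in $(H_A/U_A)/J$. By Theorem C this quotient is finite. Thus $\operatorname{rk}H_A=r$ as well.

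**Equality of Levi subgroups.** Still with $A$ of corank one, the semisimplification of $\rho|_A$ is generic for an invariant variety in $X(A)$. Work with this representation for the rest of the proof, and call its Zariski closure $L_A$.

Write $A=B*\langle a,a'\rangle$, and put $B_1=\langle B,a\rangle$ and $B_2=\langle B,a'\rangle$. The group $H_B$ contains a maximal torus of $L_A$, so it lies, up to finite index, in only finitely many connected closed subgroups of $L_A$.

Consequently, for a Zariski dense set of very general $u\in H_{B_1}^0$, the closure of $\langle B,ua'\rangle$ has one fixed identity component $I$. By Lemma 7.1, $\dim I=\dim H_{B_2}$. The elements $ua'$ normalise $I$, so $a'$ and $H_{B_1}^0$ do too. A connected subgroup containing a maximal torus has finite index in its normaliser. Hence $H_{B_1}^0\le I$.

By symmetry the dimensions agree, so $H_{B_1}^0=I$. This group is normal in $L_A$ and contains a maximal torus, so it is $L_A^0$. By Lemma 7.2, the variety in $X(A)$ is standard, and every factor of rank at least two has closure containing $L_A^0$. The lemma follows. ∎

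*Proof of Theorem B.* By Proposition 7.3, it suffices to find a generic unitary point.

**Gluing.** By Lemma 8.2 and connectedness of the poset of factors, the Levi subgroups of all $H_A^0$, for factors $A$ of rank at least two, are conjugate to one group $L_*$ defined over $k$. Also $U_B\le U_A$ whenever $B\le A$.

Let $N_*$ be the normaliser of $L_*$ in $G$. It is reductive. Let $C_*$ be its connected normal subgroup whose Lie algebra is the orthogonal complement of $\operatorname{Lie}L_*$ for the trace form. This subgroup is algebraic because the trace form is rational and positive definite on cocharacters. Then $N_*^0=L_*C_*$, the intersection $L_*\cap C_*$ is finite, and $C_*$ contains every unipotent element centralising $L_*$.

Put $\widehat L=N_*/C_*$ and
$$\mathcal T_A=U_A\backslash\{g\in G:gL_*g^{-1}\le H_A\}/C_*.$$
This is a right $\widehat L$-torsor. Transitivity follows from conjugacy of Levi subgroups. Freeness holds because an element of $U_A$ that normalises a Levi subgroup centralises it.

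Inclusions $B\le A$ give compatible isomorphisms $\mathcal T_B\to\mathcal T_A$. The group $A$ acts on $\mathcal T_A$ by left multiplication through $\rho$.

Fix a basis. Its poset of coordinate factors of rank at least two is simply connected, so their torsors are identified with a single torsor. The coordinate factors containing $x_i$ form a connected subposet, so they all give the same action of $x_i$. We obtain a homomorphism
$$\sigma:F\to\widehat L,$$
well defined up to conjugacy.

The move $x_1\mapsto x_1x_2$ preserves all coordinate factors containing $x_2$. These form a connected subposet and generate $F$. So $\sigma$ is independent of the basis.

For each factor $A$ of rank at least two, projection to a Levi subgroup of $H_A$, followed by conjugation, gives $\eta_A:A\to N_*$ with the same character as $\rho|_A$. By construction,
$$\eta_A\bmod C_*\ \text{ is conjugate to }\ \sigma|_A,\qquad \eta_A\bmod L_*\ \text{ has finite image}.\tag{12}$$
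Moreover, the closure of $\sigma(A)$ contains $\widehat L^0$.

Embed $\widehat L$ in a special linear group over $k$. The construction commutes with conjugation, with $\Gamma$, and with $\operatorname{Aut}(\mathbb C/k)$. So $[\rho]\mapsto[\sigma]$ defines a dominant $\Gamma$-equivariant rational map $s:Y\dashrightarrow Y'$ over $k$, where $Y'$ is an invariant variety. By Lemma 7.2, $Y'$ is standard.

**The map $s$ is generically finite.** The homomorphism $N_*\to N_*/C_*\times N_*/L_*$ has finite kernel and image of finite index. Homomorphisms with finite image are defined over $k$ up to conjugacy. By (12) and [Vi], every $[\rho|_A]$ is therefore algebraic over $k([\sigma])$.

Let $Z$ be the locus of $[\rho]$ over the algebraic closure of $k([\sigma])$. All restrictions to factors are constant on $Z$. For $\varphi\in\Gamma$, the variety $\varphi Z$ is the corresponding locus for another generic point. It is thus a Galois conjugate of $Z$ and has the same degree. Since $\Gamma$ has finite index, all translates of $Z$ have bounded degree. By Proposition 5.1, $Z$ is a point.

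**An invariant measure.** Write $Y'=Y(L',\varepsilon)$. Take Haar measure on the lifts of $\varepsilon$ with values in a maximal compact subgroup of $L'$, and push it to $Y'$. This measure is invariant under a finite-index subgroup of $\operatorname{Aut}(F)$, and almost every point is generic. Lift it to a measure $\mu$ on $Y$, giving equal weight to the points of each generic fibre of $s$.

By (12), almost every $[\rho]$ is unitary on every factor. The coordinates of $[\rho]$ are algebraic functions of $[\sigma]$. So (1) gives
$$\lambda(\rho)=O\big(1+|\log|f(\sigma)||\big)$$
almost everywhere, for some nonzero regular function $f$ on $Y'$. The logarithm of the modulus of a nonzero real-analytic function on a compact connected manifold is square integrable. Hence $\int\lambda^2d\mu<\infty$.

By Proposition 4.1, almost every point is unitary. Almost every point is also generic. ∎

## 9. Applications

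Let $\mathbf G$ be a split adjoint simple group over $\mathbb Z$. Call a tuple over an algebraically closed field *large* if it generates a subgroup that is irreducible on $\operatorname{Lie}\mathbf G$ and has order greater than $c_0$. This is a Zariski open condition defined over $\mathbb Z$. Choose $c_0=c_0(\mathbf G)$ so that the following two statements hold.

- Over $\mathbb C$, the large tuples are exactly the Zariski dense ones. This follows from Jordan's theorem.
- For sufficiently large $p$, a large tuple in $\mathbf G(\overline{\mathbb F}_p)$ generates a group between $(\mathbf G^\phi)'$ and $\mathbf G^\phi$, where $\phi$ is the Frobenius map of some $\mathbb F_q$-form of $\mathbf G$. See [BELS, Theorem 3.1 and the preceding discussion], and also [LP].

For large $p$, every generating tuple of $(\mathbf G^\phi)'$ is large.

*Proof of Corollary D.* Density can be tested in the adjoint group. Let $Y$ be a component of the Zariski closure of the orbit of $[\operatorname{Ad}\rho]$ that contains this point. By Theorem B, $Y=Y(L,\varepsilon)$, and $L$ contains a conjugate of $\operatorname{Ad}\mathbf G$. By Lemma 7.2, the first two entries of a generic point generate an infinite irreducible group. Being irreducible of order greater than $c_0$ is an open condition, so some tuple in the orbit begins with a dense pair $(a,b)$.

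Let $(a',b')$ be any other dense pair. Choose $z$ such that $(b,z)$ and $(a',z)$ are dense pairs; these are two nonempty Zariski open conditions. The orbit closure successively contains $(a,b,z,\dots)$, $(a',b,z,\dots)$, $(a',b',z,\dots)$, and every tuple beginning with $(a',b')$. Such tuples are dense. ∎

*Proof of Theorem A.* By [AGa], only finitely many $n$ need be considered for each $r$. So fix $\mathbf G$ and $n\ge5$.

Let $\mathcal U\subset\mathbf G^n$ be the open set of large tuples, and $\mathcal U_2$ the open set where the first pair is large. By Corollary D, the $\operatorname{Aut}(F_n)$-translates of $\mathcal U_2$ cover $\mathcal U$ in characteristic zero. Finitely many translates suffice, and these also cover $\mathcal U$ in all sufficiently large characteristics. Hence every generating tuple of $S$ is equivalent to one whose first pair is large.

Among the tuples in its orbit, choose $(g_1,\dots,g_n)$, together with a Frobenius map $\phi$ over $\mathbb F_q$, such that
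$$H=(\mathbf G^\phi)'\le\langle g_1,g_2\rangle\le\mathbf G^\phi$$
and $q$ is maximal. We claim that all the $g_i$ lie in $\mathbf G^\phi$.

Suppose that $g_3\notin\mathbf G^\phi$. For any $u,u'\in H$, the pair $(ug_3,u'g_4)$ occurs in an equivalent tuple. Choose $u,u'$ uniformly at random. The index of $H$ in $\mathbf G^\phi$ is bounded. So a proper subvariety of bounded degree contains a proportion $O(1/q)$ of $H$ or of $H^2$, with constants depending only on $\mathbf G$. We use this three times.

1. The pair fails to be large with probability $O(1/q)$.
2. By Burnside's theorem, $f(u)=\operatorname{tr}\operatorname{Ad}(ug_3)$ is nonconstant on $\mathbf G$. The subfields of $\overline{\mathbb F}_p$ of size less than $q$ contain at most $2q/p$ elements altogether. So $f(u)$ lies in one of them with probability $O(1/p)$.
3. If $f(u)\in\mathbb F_q$, then
$$\operatorname{tr}\big(\operatorname{Ad}u\,(\operatorname{Ad}g_3-\operatorname{Ad}\phi(g_3))\big)=0.$$
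By Burnside's theorem this is a nontrivial equation in $u$, so it holds with probability $O(1/q)$.

For large $p$, some pair avoids all three events. It is large, and one of its adjoint traces lies in no field of size at most $q$. This contradicts the maximality of $q$ and proves the claim.

Since $S$ is perfect, it follows that $S=H=\langle g_1,g_2\rangle$. Thus every generating tuple is equivalent to one of the form $(a,b,1,\dots,1)$. Any two of these are equivalent, through
$$(a,b,1,1,\dots)\sim(a,b,a',b',\dots)\sim(1,1,a',b',\dots)\sim(a',b',1,1,\dots).\qquad∎$$

*Proof of Corollary E.* For part 1, the restriction to $\operatorname{Inn}(F_n)$ has invariant character. By Theorem C, its semisimplification has finite image.

For part 2, let $F=A*\langle y\rangle$. The group $\rho(A)$ is generated by unipotents, and the coset $\rho(yA)$ consists of unipotents. By [AGe, Corollary 1.4], such a group is unipotent. By Theorem C, the semisimplification of $\rho$ has finite image. That image is generated by unipotents, so it is trivial.

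For part 3, Theorem B shows that a component through $[\rho]$ of the orbit closure is some $Y(L,\varepsilon)$. The characteristic polynomial is constant on the coset $\varepsilon(x_1)$ of $L^0$. A linear group with such a coset is virtually solvable [AGe, Theorem 1.1]. So $L^0$ is a torus, and $\rho(F_n)$ is virtually solvable. ∎
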